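\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cord}{Corollary D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\title[Denjoy and Herman theorems on square-tiled surfaces]{Denjoy and Herman theorems for interval exchange maps from square-tiled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

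\begin{abstract}
We prove the theorems of Denjoy and Herman for generalized interval exchange maps whose rotation number is a typical direction on a square-tiled surface with a one-cylinder direction. There are no wandering intervals, and every smooth map with zero mean nonlinearity is $C^1$-conjugate to an affine one. These results are global and hold in every genus.

We also show that a Veech surface in $\mathcal H(2)$ satisfies Denjoy's theorem in almost every direction if and only if it is arithmetic.
\end{abstract}
\maketitle

\section{Introduction}

Two global theorems govern smooth circle diffeomorphisms with irrational rotation number. By Denjoy's theorem they are topologically conjugate to rotations, and by Herman's theorem \cite{He79} the conjugacy is differentiable for almost every rotation number. Marmi, Moussa and Yoccoz \cite{MMY12} asked how much of this theory survives for generalized interval exchange transformations (i.e.t.'s), the return maps of flows on surfaces of higher genus.

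The \emph{local} theory survives with finite codimension. This was shown in \cite{MMY12} for restricted Roth type. Forni, Marmi and Matheus \cite{FMM17} extended it to a larger class, in order to treat square-tiled surfaces such as the Eierlegende Wollmilchsau. Local $C^1$-conjugacy classes are described in \cite{Gh21} and \cite{GGY26}.

The \emph{global} picture is very different. Affine i.e.t.'s with wandering intervals were found in \cite{Le87}, \cite{CG97}, \cite{Co02}, \cite{BHM10}, and they exist for almost every rotation number of genus $g\geq2$ \cite{MMY10}. This led to the expectation, formulated in \cite[\S1.2]{MMY12}, that a simple deformation of an i.e.t. with the same rotation number either is $C^1$-conjugate to it or has wandering intervals. Ghazouani and Ulcigrai \cite{GU23} proved this for almost every rotation number of genus two. Their global theorem therefore takes the existence of a topological conjugacy as a hypothesis.

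We show that on a large class of square-tiled surfaces, dense in every stratum, no such hypothesis is needed: both classical theorems hold. A \emph{section} of a directional flow is its return map to a segment in good position (\S\ref{ss.sections}). Detailed statements are in Section \ref{s.statements}.

\begin{thma}[see Theorem \ref{t.denjoy} and Proposition \ref{p.origami}]
Let $X$ be a square-tiled surface with a periodic direction whose cylinders have homologous core curves, for instance a one-cylinder direction. Let $T_0$ be a section of the flow in almost any direction. Then every generalized i.e.t. of class $C^{1+BV}$ with the rotation number of $T_0$ is topologically conjugate to $T_0$.

The same conclusion holds for a residual set of i.e.t.'s $T_0$ with any given irreducible combinatorial data.
\end{thma}

Theorem A applies to the Eierlegende Wollmilchsau and the Ornithorynque. It also applies to one-cylinder square-tiled surfaces, which equidistribute in each component of each stratum and make up a positive proportion of all square-tiled surfaces there \cite{DGZZ20}.

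\begin{thmb}[see Theorem \ref{t.herman}]
Let $X$ be a square-tiled surface with a one-cylinder direction, and let $T_0$ be a section of the flow in almost any direction. Then every generalized i.e.t. $T$ of class $C^{2+BV}$ with the rotation number of $T_0$ and with $\int D\log DT=0$ is $C^1$-conjugate to an affine i.e.t. The $C^1$-conjugacy classes of such maps are parametrized by an explicit finite-dimensional vector space.
\end{thmb}

The integral condition is necessary. Theorem B has no smallness assumption, and the slopes of the affine model may lie in the unstable space of the Kontsevich--Zorich cocycle. Results of this form were known in genus one \cite{CS14}, \cite{BT24}.

The next theorem shows that arithmeticity is the real cause of these phenomena.

\begin{thmc}[see Theorem \ref{t.dichotomy}]
Let $X$ be a Veech surface in $\mathcal H(2)$. If $X$ is arithmetic, the conclusions of Theorems A and B hold in almost every direction. If it is not, then in almost every direction there is an affine i.e.t. with a wandering interval and with the rotation number of that direction.
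\end{thmc}

All these surfaces have the same Lyapunov exponents $\pm1,\pm1/3$, and almost every direction on them is of restricted Roth type. So neither the Lyapunov spectrum nor the Diophantine conditions of the local theory can detect the dichotomy.

\begin{cord}[see Corollary \ref{c.nonrigid}]
Let $T_0$ be as in Theorem A, with $g\geq2$. There are $C^\infty$ simple deformations of $T_0$, arbitrarily close to $T_0$, which are topologically conjugate but not $C^1$-conjugate to $T_0$.
\end{cord}

In particular, the full measure condition in the rigidity theorem of \cite{GU23} cannot be replaced by restricted Roth type. The singular conjugacies of \cite{TU22} are of another kind: they come from central slope vectors with nonzero boundary.

\smallskip
The proof of Theorem A starts from a geometric observation. When the flow is close to a one-cylinder direction, \emph{every} point winds around the cylinder either in its future or in its past, and each turn is equidistributed with bounded error. This gives a one-sided Denjoy--Koksma inequality, which is enough for Denjoy's argument. Such cylinders have been used before to obtain recurrence and ergodicity on infinite covers \cite{HLT11}, \cite{RT12}.

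Theorem B is harder, because the renormalizations of $T$ may diverge, so that the a priori bounds of \cite{GU23} are not available. We replace them by a uniform ergodic theorem with weights $DT^n$ and a polynomial rate (Proposition \ref{p.weighted}), proved by a Doeblin-type argument. It shows that special Birkhoff sums of $\log DT$ are almost piecewise constant. The correction scheme of \cite{MMY05} and \cite{FMM17} then produces the affine model.

For Theorem C we look for an orbit along which a Birkhoff sum has an isolated maximum, as in \cite{CG97}, \cite{BHM10}, \cite{MMY10}. Near a two-cylinder direction all the high maxima occur on one horizontal segment, so their differences are periods. A Liouville inequality in the trace field shows that these periods are large.

\smallskip
Section \ref{s.prelim} fixes the notation and introduces our Diophantine conditions, and Section \ref{s.statements} states the results. The conditions are verified on square-tiled surfaces in Section \ref{s.origami}. Sections \ref{s.denjoy}, \ref{s.herman} and \ref{s.veech} contain the proofs of Theorems A, B and C.

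\section{Preliminaries}\label{s.prelim}

\subsection{Generalized interval exchange maps}\label{ss.giet}
We follow the notation of \cite{MMY12} and \cite{FMM17}. A \emph{generalized i.e.t.} $T$ of $I=[0,1]$ maps $d$ intervals $I^t_\alpha$ onto $d$ intervals $I^b_\alpha$ by increasing homeomorphisms. The combinatorial data are always irreducible, and $d=2g+s-1$. The map is \emph{of class $C^{r+BV}$} if its branches extend to $C^r$-diffeomorphisms of the closed intervals and $D^rT$ has bounded variation. It is \emph{affine} if $\log DT$ is constant on each $I^t_\alpha$. A point is \emph{regular} if all its positive and negative iterates are defined. The variation $\Var f$ of a function is taken over all of $I$, jumps included.

Throughout, $T_0$ is a standard i.e.t. without connections. We say that $T$ \emph{has the rotation number of $T_0$} if the two maps have the same Rauzy--Veech path. There is then a continuous nondecreasing surjection $h$ of $I$ which matches the singularities and satisfies $h\circ T=T_0\circ h$ \cite[\S2.4]{MMY12}. Either $h$ is a conjugacy, or it collapses an interval, which is then wandering. A \emph{simple deformation} of $T_0$ has the same singularities as $T_0$ and agrees with it near the endpoints of every $I^t_\alpha$.

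Consider a sequence $(y_n)_{n\in\Z}$ such that $y_n$ lies in the closure of some $I^t_{\alpha_n}(T_0)$ and $y_{n+1}$ is its image under that branch. As there is no connection, $y_n$ is an endpoint of $I^t_{\alpha_n}(T_0)$ for at most two values of $n$, which are consecutive and correspond to the same side. Hence $(y_n)$ is an orbit of the right-continuous or the left-continuous extension of $T_0$. We call it a \emph{one-sided orbit}. One-sided orbits are injective and dense, and they are exactly the limits of regular orbits. If $x$ is regular for $T$, then $(h(T^nx))$ is a one-sided orbit.

\subsection{Roth type}\label{ss.roth}
Let $\Gamma\simeq\R^d$ be the space of functions which are constant on each $I^t_\alpha(T_0)$. Let $S(m,n)$ be the special Birkhoff sum operators of the Rauzy--Veech algorithm and $B(m,n)$ their matrices on $\Gamma$. Put $n_0=0$, let $n_{k+1}$ be the first time at which $B(n_k,n_{k+1})$ is positive, and set $Q_k=\|B(0,n_k)\|$. This sequence grows at least exponentially.

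The stable space $\Gamma_s$ consists of the $\chi\in\Gamma$ with $\|B(0,n_k)\chi\|=O(Q_k^{-\sigma})$ for some $\sigma>0$. One $\sigma$ works for all of them. Write $B_s$ and $B_\flat$ for the cocycles induced on $\Gamma_s$ and on $\Gamma/\Gamma_s$. We use two of the three conditions which define \emph{Roth type} \cite{MMY05}: for all $\varepsilon>0$ and $k\leq l$,
\begin{itemize}
\item[(a)] $\|B(n_k,n_{k+1})\|=O_\varepsilon(Q_k^\varepsilon)$;
\item[(c)] $\|B_s(n_k,n_l)\|+\|B_\flat(n_k,n_l)^{-1}\|=O_\varepsilon(Q_l^\varepsilon)$.
\end{itemize}
Roth type is called \emph{restricted} if $\dim\Gamma_s=g$. We need the following known facts.
\begin{itemize}
\item[(F1)] Assume (a). If $\varphi$ is continuous on the closure of each $I^t_\alpha(T_0)$ and $\|S(0,n_k)\varphi\|_\infty=O(Q_k^{-\omega})$ for some $\omega>0$, then $\varphi=\psi\circ T_0-\psi$ with $\psi\in C^0(I)$. See \cite[\S3.2]{MMY12} and \cite[Proposition 4.3]{FMM17}.
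\item[(F2)] If $\chi\in\Gamma$ has zero Lebesgue mean, some affine i.e.t. with the rotation number of $T_0$ has log-slope vector $\chi$. See \cite[\S2]{MMY10}.
\end{itemize}

\subsection{Piecewise constant coboundaries}\label{ss.gamma}
Let $\Gamma_0\subset\Gamma$ be the hyperplane of functions with zero mean. Let $\Gamma_\partial\subset\Gamma$ be the kernel of the boundary operator $\partial$ of \cite[\S3.1]{MMY12}. It is symplectic of dimension $2g$. Let $\Gamma_{T_0}$ be the space of $\chi\in\Gamma$ of the form $\psi\circ T_0-\psi$ with $\psi\in C^0(I)$.

We have $\Gamma_{T_0}\subset\Gamma_0\cap\Gamma_\partial$. The vectors of $\Gamma_{T_0}$ tend to zero under the cocycle, so $\Gamma_{T_0}$ is isotropic and $\dim\Gamma_{T_0}\leq g$. For restricted Roth type, (F1) gives $\Gamma_{T_0}=\Gamma_s$.

\subsection{Sections of translation flows}\label{ss.sections}
Let $\theta$ be a direction without saddle connections on a translation surface $X$, with unit vector $e_\theta$. Marked points count as cone points. A transverse segment $I$ with no cone point in its interior is \emph{in good position} if each endpoint is a cone point, or is joined to one by a piece of trajectory which does not meet the interior of $I$. The return map to $I$, rescaled to $[0,1]$, is an i.e.t. without connections. We call it a \emph{section} of $(X,\theta)$.

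On every translation surface, the sections in almost every direction are of Roth type. They are of restricted Roth type if the orbit closure has no zero exponent. See \cite[\S1.2.2]{CE15} and \cite[Appendix C]{MMY12}. We write $g_t=\mathrm{diag}(e^t,e^{-t})$ for the Teichm\"uller flow.

\subsection{Koksma times and cyclic times}
The \emph{discrepancy} of $n$ points $y_k\in I$ is the supremum of $|\#\{k:y_k\in U\}-n|U||$ over all intervals $U\subset I$. It depends continuously on the points. A \emph{tower of height $q$} is a disjoint union of intervals $J,T_0J,\dots,T_0^{q-1}J$ such that $T_0,\dots,T_0^q$ are continuous on $J$.

\begin{definition}\label{d.times}
An integer $q$ is a \emph{Koksma time with constant $K$} if, for every regular $y$, at least one of the two segments
$$(T_0^ky)_{0\leq k<2q},\qquad (T_0^ky)_{-2q\leq k<0}$$
has discrepancy at most $K$. It is a \emph{cyclic time} if there is moreover a tower $R$ of height $q$ such that this segment can always be chosen with $T_0^{2q}y\in R$, respectively $T_0^{-2q}y\in R$.

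We say that $T_0$ is of \emph{Denjoy type} if it has infinitely many Koksma times with the same constant. It is of \emph{cyclic type} if it has cyclic times $q_1,q_2,\dots$ with the same constant such that $q_{j+1}\geq10q_j$ and $\log q_j=O(j)$.
\end{definition}

\section{Statement of the main results}\label{s.statements}

\subsection{Absence of wandering intervals}

\begin{theorem}\label{t.denjoy}
If $T_0$ is of Denjoy type, every generalized i.e.t. of class $C^{1+BV}$ with the rotation number of $T_0$ is topologically conjugate to $T_0$.
\end{theorem}

\begin{proposition}\label{p.origami}
Let $X$ be a square-tiled surface.
\begin{enumerate}
\item If $X$ has a periodic direction whose core curves are all homologous, then for almost every $\theta$ all sections of $(X,\theta)$ are of Denjoy type.
\item If $X$ has a one-cylinder direction, then for almost every $\theta$ all sections of $(X,\theta)$ are of cyclic type.
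\end{enumerate}
Moreover, for any irreducible combinatorial data, Denjoy type is residual in the simplex of length data.
\end{proposition}

The Eierlegende Wollmilchsau and the Ornithorynque \cite{FMZ11} have two horizontal cylinders whose cores together separate the surface. So they satisfy the hypothesis of (1).

\begin{corollary}\label{c.nonrigid}
If $T_0$ is of Denjoy type and $g\geq2$, every $C^\infty$ neighborhood of $T_0$ contains simple deformations which are topologically conjugate but not $C^1$-conjugate to $T_0$.
\end{corollary}

\subsection{Global linearization}

\begin{theorem}\label{t.herman}
Let $T_0$ be of Roth type and of cyclic type. Let $T$ be a generalized i.e.t. of class $C^{2+BV}$ with the rotation number of $T_0$ and with
$$\sum_\alpha\int_{I^t_\alpha(T)}D\log DT\,dx=0.$$
Then $T$ is $C^1$-conjugate to an affine i.e.t. The class of its log-slope vector in $\Gamma_0/\Gamma_{T_0}$ is a complete invariant of $C^1$-conjugacy for such maps $T$, and every class occurs.
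\end{theorem}

Conjugacies are understood to preserve orientation. For restricted Roth type, $\Gamma_0/\Gamma_{T_0}$ has dimension $g+s-2$. The integral above is the sum of the components of $\partial\log DT$, so it is a $C^1$-conjugacy invariant and must vanish.

\subsection{The dichotomy in $\mathcal H(2)$}

\begin{theorem}\label{t.dichotomy}
Let $X\in\mathcal H(2)$ be a Veech surface.
\begin{enumerate}
\item If $X$ is arithmetic, then for almost every $\theta$ all sections of $(X,\theta)$ satisfy the hypotheses of Theorems \ref{t.denjoy} and \ref{t.herman}.
\item Otherwise, for almost every $\theta$ and every section $T_0$ of $(X,\theta)$, some affine i.e.t. with the rotation number of $T_0$ has a wandering interval.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not know whether Theorem \ref{t.herman} extends to directions with several homologous cylinders, as on the Eierlegende Wollmilchsau. We also leave open whether part (2) of Theorem \ref{t.dichotomy} holds for all non-arithmetic Veech surfaces.
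\end{remark}

\section{Proof of Proposition \ref{p.origami}}\label{s.origami}

\subsection{Turning around a cylinder}

\begin{lemma}\label{l.cylinder}
Fix a section $T_0$ of $(X,\theta)$ on a segment $I$. Let $\xi$ be a periodic direction whose cores are homologous, with holonomy $v$, and whose cylinders have area at least $a$. Suppose that
\begin{equation}\label{e.approx}
|v|\cdot|v\wedge e_\theta|\leq a/10 .
\end{equation}
If $|v|$ is large enough, $T_0$ has a Koksma time $q\asymp|v|$ with constant $16$. If there is only one cylinder, $q$ is a cyclic time.
\end{lemma}

\begin{proof}
The direction $\xi$ is close to $\theta$, hence transverse to $I$. A \emph{cross-cut} is a segment parallel to $I$ which crosses a cylinder $C$ from one boundary to the other. A \emph{turn} is a half-open piece of trajectory in $C$ which goes once around $C$, from a cross-cut to the same cross-cut.

Write $v=v_1e_I+v_2e_\theta$, with $e_I$ a unit vector along $I$. A turn lasts a time $|v_2|\sim|v|$, and a trajectory crosses $C$ in
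$$A=\frac{\mathrm{area}(C)}{|v_2|\,|v\wedge e_\theta|}\geq8$$
turns. Let $t\in[0,A]$ be the affine height function on $C$ which is constant along $\xi$ and increases by $1$ during each turn.

Two distinct closed geodesics in direction $\xi$ are disjoint and homologous, so they bound a subsurface. They cross $I$ in the same sense, so their crossings alternate along $I$. Thus the numbers of their crossings with a subsegment $U\subset I$ differ by at most $1$. The average of this number over all the closed geodesics is $\kappa|U|$, where $|I|$ is normalized to $1$ and $\kappa\asymp|v|$ does not depend on $U$.

The set $U\cap C$ consists of full cross-cuts and at most two partial ones. A turn and a closed geodesic of $C$ both meet each full cross-cut exactly once, and each partial one at most once. Hence
\begin{equation}\label{e.turn}
\big|\#(\text{turn}\cap U)-\kappa|U|\big|\leq3 .
\end{equation}
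Let $q$ be the number of crossings of $I$ with the middle geodesic of one of the cylinders, so that $|q-\kappa|\leq1$.

Let $y\in I$ be regular. If $t(y)\leq A/2$, its forward trajectory makes at least four turns in its cylinder. Otherwise its backward trajectory does. By \eqref{e.turn}, the first two of these turns meet $I$ in $2q\pm8$ points. So the corresponding orbit segment of length $2q$ has discrepancy at most $6+8+2=16$.

Suppose now that there is one cylinder. The endpoints of $I$ are joined to cone points by pieces of trajectory of fixed length. For large $|v|$, their heights are therefore within $1/4$ of $0$ or $A$. Hence exactly $q$ components of $I\cap C$ meet the zone $\{1/4<t<A-1/4\}$, and they cross it completely.

Let $J$ be the part $\{1/4<t<A-5/4\}$ of one of these components. A turn starting in $J$ stays in the zone and meets the $q$ components in a fixed order. So $J$ is the base of a tower $R$ of height $q$, and $R$ contains $I\cap\{5/4<t<A-5/4\}$. Return times to $I$ are bounded, so the segment of length $2q$ chosen above lasts a time $2|v_2|+O(1)$. It moves the height of $y$ by $2+o(1)$ in the direction of $A/2$. As $A\geq8$, it ends in $R$.
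\end{proof}

\subsection{Almost every direction}
Normalize the area of $X$ to $1$. The orbit $SL(2,\R)\cdot X$ is closed and has finite volume. Let $a$ be the smallest area of a cylinder in the given periodic direction. Consider the surfaces in the orbit which have a direction of the same kind, with cylinders of area at least $a$, and whose core holonomy $(x,y)$ satisfies
$$1<|y|<2,\qquad |x|<a/30 .$$
They form a nonempty open set. For almost every $\theta$, the Teichm\"uller geodesic of $(X,\theta)$ spends a positive proportion of time in this set \cite[Theorem 1.1]{CE15}.

A visit at a large time $t$ gives a vector $v$ on $X$ which satisfies \eqref{e.approx} and $e^t<|v|<3e^t$. We can thus select such vectors $v_j$ with $\log|v_j|=O(j)$ and with ratios $|v_{j+1}|/|v_j|$ larger than any given constant. Lemma \ref{l.cylinder} now gives (1) and (2).

\subsection{Residual sets}
Let $T_0$ have no connection and let $q$ be a Koksma time with constant $16$. Nearby i.e.t.'s have the same itineraries of length $4q+1$, and their orbit segments of this length are close to those of $T_0$. So $q$ is a Koksma time for them, with constant $17$. By Baire's theorem, it suffices to show that i.e.t.'s without connections and with infinitely many Koksma times of constant $16$ are dense.

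Let $\lambda$ be the length vector of a uniquely ergodic i.e.t. without connections. For large $n$, a row $p$ of $B(0,n)$ is a positive integer vector, projectively close to $\lambda$. The i.e.t. with lengths $p$ consists of a single periodic tower: it permutes the unit intervals cyclically. Its suspension with data $p+i\tau$, where $\tau=\pi_b-\pi_t$, is square-tiled and has one vertical cylinder. The i.e.t.'s with lengths $p+u\tau$, for small $u$, are sections of the nearby directions. By the previous subsection, almost all of them have the required property. \qed

\section{Proof of Theorem \ref{t.denjoy} and Corollary \ref{c.nonrigid}}\label{s.denjoy}

\subsection{A one-sided Denjoy--Koksma inequality}\label{ss.dk}
Let $T_0$ be of Denjoy type with constant $K$. A typical point of an ergodic invariant measure is regular and equidistributes towards this measure in both time directions. The Koksma times force the measure to be Lebesgue. So $T_0$ is uniquely ergodic, and orbit segments of length $n$ have discrepancy $o(n)$, uniformly. By continuity, this and the property defining Koksma times pass to one-sided orbits.

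Let $T$ be as in Theorem \ref{t.denjoy}. Put $\varphi=\log DT$ and $V=\Var\varphi$, and let $\mu$ be the measure with $\mu([0,x])=h(x)$. Since $h$ is monotone, the discrepancy of points $x_k$ with respect to $\mu$ is at most the discrepancy $\Delta$ of the points $h(x_k)$. Koksma's inequality (integration by parts) gives
$$\Big|\sum_{k=0}^{n-1}\varphi(x_k)-n\int\varphi\,d\mu\Big|\leq V\Delta .$$
Thus $\log DT^n=n\int\varphi\,d\mu+o(n)$, uniformly. Since $\int_I DT^n\,dx=1$, we get
\begin{equation}\label{e.mean}
\int\varphi\,d\mu=0 .
\end{equation}
Consequently, for every Koksma time $q$ and every regular point $x$ of $T$,
\begin{equation}\label{e.dk}
\max\big(DT^{2q}(x),\,DT^{-2q}(x)\big)\geq e^{-KV}.
\end{equation}

\subsection{End of the proof of Theorem \ref{t.denjoy}}
Suppose that $h$ collapses an interval $J$. One-sided orbits are injective, so the sets $T^nJ$, $n\in\Z$, are disjoint up to countable sets. Hence $\int_J\sum_{n\in\Z}DT^n\,dx\leq1$. It follows that $DT^n(x)\to0$ as $|n|\to\infty$ for almost every $x\in J$. This contradicts \eqref{e.dk}. \qed

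\subsection{Proof of Corollary \ref{c.nonrigid}}
Since $\dim(\Gamma_0\cap\Gamma_\partial)\geq2g-1>g$, there is $\chi\in\Gamma_0\cap\Gamma_\partial$ outside $\Gamma_{T_0}$. For $u\neq0$, let $A_u$ be an affine i.e.t. given by (F2), with log-slope vector $u\chi$. By Theorem \ref{t.denjoy} it is topologically conjugate to $T_0$. It is not $C^1$-conjugate to $T_0$, because $u\chi\notin\Gamma_{T_0}$.

As $u\to0$, every limit of the images of Lebesgue measure under the conjugacies is invariant on the space of one-sided orbits. By unique ergodicity, the lengths of $A_u$ tend to those of $T_0$.

Let $P$ be the set of endpoints of the intervals $I^t_\alpha(A_u)$ and $I^b_\alpha(A_u)$. The condition $\partial\chi=0$ says exactly that there is a function $\psi$ on $P$ with $\chi_\alpha=\psi(p)-\psi(p')$ whenever the branch $\alpha$ sends the endpoint $p$ to $p'$. Choose a $C^\infty$ diffeomorphism $k_u$ of $I$ which sends each $p\in P$ to the corresponding endpoint for $T_0$, and which is affine near $p$ with slope $e^{u\psi(p)}$. This can be done with $k_u\to\mathrm{id}$ in $C^\infty$. Then $k_u\circ A_u\circ k_u^{-1}$ is a simple deformation of $T_0$, and it tends to $T_0$. \qed

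\section{Proof of Theorem \ref{t.herman}}\label{s.herman}

\subsection{A weighted ergodic theorem}
Let $T_0$ be of cyclic type, with times $q_j$ and constant $K$. Let $\varphi$ be a function with $V=\Var\varphi<\infty$ and zero Lebesgue mean. For a regular orbit $x_n=T_0^nx$, define weights by
$$w_0=1,\qquad w_{n+1}=e^{\varphi(x_n)}w_n\quad(n\in\Z).$$
We write $W[k,l)$ and $W[k,l]$ for the sums of the weights over intervals of integers. A probability measure $m$ without atoms is \emph{conformal} if $m(T_0E)=\int_Ee^\varphi\,dm$ for all Borel sets $E$.

\begin{proposition}\label{p.weighted}
There is at most one conformal measure $m$. If it exists, there are $C,\delta>0$ such that
$$\Big|\sum_{k\leq n<l}\Big(f(x_n)-\int f\,dm\Big)w_n\Big|\leq CL^{-\delta}\,\Var(f)\,W[k-L,l+L]$$
for every $f$ of bounded variation, every regular orbit, and all integers $k\leq l$ and $L\geq1$.
\end{proposition}

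\begin{proof}
\emph{Step 1: the weights do not concentrate.} Put $C_0=e^{KV}$ and $\vartheta=C_0/(1+C_0)$. Put $L_0=0$, $L_j=3q_j$ and $W_j(k)=W[k-L_j,k+L_j]$.

By Koksma's inequality, every $n\in\Z$ has a partner $n'=n\pm2q_j$ such that
\begin{equation}\label{e.partner}
w_n\leq C_0w_{n'},\qquad x_{n'}\in R_j,
\end{equation}
where $R_j$ is the tower of the cyclic time $q_j$. Since $L_{j-1}<q_j$, the map $n\mapsto n'$ sends $[k-L_{j-1},k+L_{j-1}]$ injectively into its complement in $[k-L_j,k+L_j]$. Hence $W_{j-1}\leq C_0(W_j-W_{j-1})$, and
\begin{equation}\label{e.doubling}
W_i(k)\leq\vartheta^{j-i}\,W_j(k)\qquad(i\leq j).
\end{equation}

\emph{Step 2: the inductive statement.} Assume $\Var f\leq1$. For $k\leq l$ write $W=W[k,l)$ and $E_j=W_j(k)+W_j(l)$. Say that $[a,b]$ \emph{confines $f$ at level $j$} if
\begin{equation}\label{e.confine}
aW-(b-a)E_j\leq\sum_{k\leq n<l}f(x_n)w_n\leq bW+(b-a)E_j
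\end{equation}
for all regular orbits and all $k\leq l$. Let
$$c=\frac{e^{-2V}}{8C_0},\qquad\text{and fix $p$ with }\ (41+16V)\,\vartheta^p\leq c .$$
We claim that for every $\ell\geq0$, some interval of length $(1-c)^\ell$ confines $f$ at level $\ell p$. For $\ell=0$, take an interval of length $1$ containing the values of $f$.

Suppose that $[a,b]$, of length $\Delta=(1-c)^\ell$, confines $f$ at level $i=\ell p$. Put $j=i+p$ and $q=q_j$, and let $J$ be the base of $R_j$. Fix a regular point $y\in J$, with orbit $y_r$ and weights $v_r$. Replacing $f$ by $-f$ if necessary, we may assume that $\bar f=f-a$ satisfies
\begin{equation}\label{e.reference}
\sum_{0\leq r<q}\bar f(y_r)v_r\geq\frac\Delta2\sum_{0\leq r<q}v_r .
\end{equation}
By \eqref{e.confine} and \eqref{e.doubling}, for all $k'\leq l'$,
\begin{equation}\label{e.old}
\sum_{k'\leq n<l'}\bar f(x_n)w_n\geq-\Delta\vartheta^p\big(W_j(k')+W_j(l')\big).
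\end{equation}

\emph{Step 3: one run through the tower.} A \emph{run} is an interval $[n,n+q)$ with $x_n\in J$. Distinct runs are disjoint. For a run, put
$$W_n^*=W[n-3q,n+4q],\qquad \rho_r=e^{-V}\frac{v_rw_n}{w_{n+r}}\quad(0\leq r<q).$$
The points $x_{n+r}$ and $y_r$ lie in the same floor of the tower, and the floors are disjoint intervals. Therefore $e^{-2V}\leq\rho_r\leq1$, the sequence $\rho_r$ has variation at most $V$, and $\sum_r|f(x_{n+r})-f(y_r)|\leq1$.

We split the weight $w_{n+r}$ as $\rho_rw_{n+r}+(1-\rho_r)w_{n+r}$. The first part is proportional to $v_r$. By \eqref{e.reference} and \eqref{e.doubling},
\begin{align*}
\sum_r\bar f(x_{n+r})\rho_rw_{n+r}&\geq\frac\Delta2\sum_r\rho_rw_{n+r}-\max_rw_{n+r}\\
&\geq\frac\Delta2e^{-2V}W[n,n+q)-\vartheta^jW_n^* .
\end{align*}
For the second part, write $1-\rho_r=\int_0^1\mathbf 1_{\{1-\rho_r>u\}}\,du$. The set $\{r:1-\rho_r>u\}$ is a union of $N(u)$ intervals, and $\int_0^1N(u)\,du\leq1+V$. Applying \eqref{e.old} to each of these intervals gives
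$$\sum_r\bar f(x_{n+r})(1-\rho_r)w_{n+r}\geq-2(1+V)\Delta\vartheta^pW_n^* .$$
Since $\vartheta^p\leq1-c$, we have $\vartheta^j\leq\Delta\vartheta^p$. Altogether,
\begin{equation}\label{e.run}
\sum_r\bar f(x_{n+r})w_{n+r}\geq\frac\Delta2e^{-2V}W[n,n+q)-(3+2V)\Delta\vartheta^pW_n^* .
\end{equation}

\emph{Step 4: summing over runs.} Cut $[k,l)$ into the runs it contains and the gaps between them. Use \eqref{e.run} on the runs and \eqref{e.old} on the gaps. Every endpoint of a gap is $k$, $l$ or an endpoint of a run. Thus
$$\sum_{k\leq n<l}\bar f(x_n)w_n\geq\frac\Delta2e^{-2V}\sum_{\text{runs}}W[n,n+q)-(5+2V)\Delta\vartheta^p\sum_{\text{runs}}W_n^*-\Delta\vartheta^pE_j .$$
An integer belongs to at most $8$ of the windows $[n-3q,n+4q]$, so
$$\sum_{\text{runs}}W_n^*\leq8(W+E_j).$$
The partner \eqref{e.partner} of any integer in $[k+3q,l-3q)$ belongs to a run contained in $[k,l)$, and the partner map is at most two-to-one. So
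$$\sum_{\text{runs}}W[n,n+q)\geq\frac{W-E_j}{2C_0}.$$
With our choice of $c$ and $p$, we obtain
$$\sum_{k\leq n<l}\bar f(x_n)w_n\geq2c\Delta(W-E_j)-c\Delta(W+E_j)=c\Delta W-3c\Delta E_j .$$
As $3c\leq1-c$, this is the lower bound in \eqref{e.confine} for the interval $[a+c\Delta,b]$ at level $j$. The upper bound follows from level $i$, because $E_i\leq\vartheta^pE_j\leq(1-c)E_j$. The claim is proved.

\emph{Step 5: conclusion.} If $m$ is conformal, then $\int f(x_n)w_n\,dm(x)=\int f\,dm$ and $\int w_n\,dm=1$ for all $n$. Integrate \eqref{e.confine} with $k=0$, divide by $l$ and let $l\to\infty$. We see that $\int f\,dm$ belongs to every confining interval. These intervals do not depend on $m$, so $m$ is unique. Moreover,
$$\Big|\sum_{k\leq n<l}\Big(f(x_n)-\int f\,dm\Big)w_n\Big|\leq(1-c)^\ell(W+E_{\ell p}).$$
Take the largest $\ell$ with $L_{\ell p}\leq L$. Then $W+E_{\ell p}\leq3W[k-L,l+L]$. Since $\log q_j=O(j)$, we also have $(1-c)^\ell\leq CL^{-\delta}$.
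\end{proof}

\subsection{Special Birkhoff sums of $\log DT$}
Let $T$ be as in Theorem \ref{t.herman}. By Theorem \ref{t.denjoy}, $h$ is a homeomorphism. Put
$$\varphi=(\log DT)\circ h^{-1},\qquad f=(D\log DT)\circ h^{-1},\qquad m=h_*\mathrm{Leb}.$$
Both functions have bounded variation, and $\varphi$ has zero Lebesgue mean by \eqref{e.mean}. The measure $m$ is conformal, and $\int f\,dm=0$ by hypothesis. The weights along the orbit of $h(x)$ are the numbers $DT^n(x)$.

Let $J$ be one of the intervals exchanged by the Rauzy--Veech induced map of $T$ at step $n_k$, and let $r$ be its return time. On $J$ we have
$$D\log DT^r=\sum_{0\leq n<r}(D\log DT)\circ T^n\cdot DT^n .$$
Apply Proposition \ref{p.weighted} with $L=r$ and integrate over $J$. Any $r$ consecutive sets $T^nJ$ are disjoint, so
$$\operatorname{osc}_J\log DT^r\leq Cr^{-\delta}\sum_{-r\leq n\leq2r}|T^nJ|\leq4Cr^{-\delta}.$$
Positivity of $B(n_{k-1},n_k)$ gives $r\geq Q_{k-1}/C$.

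Call a sequence indexed by $k$ \emph{small} if it is $O(Q_k^{-\omega})$ for some $\omega>0$. By (a), smallness is preserved when we shift the index by one or multiply by $\|B(n_{k-1},n_k)\|$. We have shown that
\begin{equation}\label{e.almostconstant}
S(0,n_k)\varphi=c_k+\text{small}
\end{equation}
in the uniform norm, with $c_k$ piecewise constant. We take $c_0=0$.

\subsection{The affine model}
We now follow the correction argument of \cite{MMY05} and \cite[\S4.4]{FMM17}. By \eqref{e.almostconstant}, the vectors $e_k=c_k-B(n_{k-1},n_k)c_{k-1}$ are small. By (c), the series $\sum_{l\geq1}B_\flat(0,n_l)^{-1}e_l$ converges in $\Gamma/\Gamma_s$. Let $\chi\in\Gamma$ represent its sum. Modulo the stable space at step $n_k$,
$$c_k-B(0,n_k)\chi\equiv-\sum_{l>k}B_\flat(n_k,n_l)^{-1}e_l ,$$
and the right-hand side is small. So $c_k-B(0,n_k)\chi=s_k+\text{small}$, with $s_k$ stable.

The stable vectors $e'_0=s_0$ and $e'_k=s_k-B(n_{k-1},n_k)s_{k-1}$ are small, say $O(Q_k^{-\omega})$. We have $s_k=\sum_{l\leq k}B(n_l,n_k)e'_l$, and we bound the terms in two ways.
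\begin{itemize}
\item If $Q_l\leq Q_k^{\sigma/2d}$, write $B(n_l,n_k)=B(0,n_k)B(0,n_l)^{-1}$. The matrices are unimodular, so the term is $O(Q_k^{-\sigma}Q_l^{d-1})=O(Q_k^{-\sigma/2})$.
\item Otherwise, (c) shows that the term is $O_\varepsilon(Q_k^{\varepsilon-\omega\sigma/2d})$.
\end{itemize}
There are $O(\log Q_k)$ terms, so $s_k$ is small. Hence $S(0,n_k)(\varphi-\chi)$ is small, and (F1) gives
\begin{equation}\label{e.cohom}
\varphi=\chi+\psi\circ T_0-\psi,\qquad\psi\in C^0(I).
\end{equation}
In particular $\chi\in\Gamma_0$. Let $\Phi$ be the $C^1$-diffeomorphism of $I$ whose derivative is proportional to $e^{-\psi\circ h}$. By \eqref{e.cohom}, $\Phi\circ T\circ\Phi^{-1}$ is affine, with log-slope vector $\chi$.

\subsection{End of the proof of Theorem \ref{t.herman}}
Let $T'$ be a second such map, with data $h',\varphi',m',\chi'$. The only increasing conjugacy between $T$ and $T'$ is $h'^{-1}\circ h$. If it is a $C^1$-diffeomorphism, then $\varphi-\varphi'$ is the coboundary of a continuous function. So $\chi-\chi'\in\Gamma_{T_0}$.

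Conversely, if $\chi-\chi'\in\Gamma_{T_0}$, then $\varphi-\varphi'=\psi\circ T_0-\psi$ with $\psi$ continuous. The measure $e^\psi m'$, once normalized, is conformal for $\varphi$. By Proposition \ref{p.weighted} it equals $m$. This says that $h^{-1}\circ h'$ has a continuous positive derivative. Finally, every class in $\Gamma_0/\Gamma_{T_0}$ occurs, by (F2). \qed

\section{Proof of Theorem \ref{t.dichotomy}}\label{s.veech}

An arithmetic Veech surface is a linear image of a square-tiled surface \cite{GJ00}. In $\mathcal H(2)$, every square-tiled surface has a one-cylinder direction \cite{HL06}, \cite{Mc05}. So part (1) follows from Proposition \ref{p.origami} and \S\ref{ss.sections}. From now on, $X$ is not arithmetic.

\subsection{The conjugate plane}
After a linear change of coordinates, the holonomy map embeds $H_1(X,\Z)$ into $\Bbbk^2$, where $\Bbbk$ is a real quadratic field. The two coordinates of the Galois conjugate of this map span the symplectic complement $H\subset H^1(X,\R)$ of the tautological plane \cite{Mc03}.

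Let $\M=SL(2,\R)\cdot X$, with its invariant probability measure $\nu$. It suffices to prove (2) for the vertical flow $\phi^\tau$ of $\nu$-almost every $Y\in\M$. Let $\|\cdot\|_Y$ be the Hodge norm on $H$. For $z\in H_1(Y,\Z)$ put
$$N_Y(z)=\sup\{|\psi(z)|:\psi\in H,\ \|\psi\|_Y\leq1\}.$$

Let $\K\subset\M$ be any rotation-invariant compact set of positive measure. The norm of a nonzero algebraic integer has modulus at least $1$. By compactness, there is $c>0$ such that
\begin{equation}\label{e.liouville}
|\hol_Y(z)|\cdot N_Y(z)\geq c\qquad(Y\in\K,\ z\neq0).
\end{equation}
Also by compactness, the surfaces $Y\in\K$ have bounded diameter, and each $\psi\in H$ is represented by a closed form of size at most $C\|\psi\|_Y$ in the flat metric. In particular, $N_Y(z)$ is at most $C$ times the length of any curve representing $z$.

The Lyapunov exponents of $H$ are $\pm1/3$ \cite{Ba07}. So for almost every $Y$ there is a basis $\chi,\chi'$ of $H$ with
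$$\|\chi\|_{g_tY}=e^{t/3+o(t)},\qquad\|\chi'\|_{g_tY}=e^{-t/3+o(t)}\qquad(t\to\pm\infty),$$
and the angle between these vectors is $e^{o(t)}$. We will also use the following consequence of Birkhoff's theorem: the gaps between visits of $g_tY$ to a set of positive measure are $o(|t|)$, even if $t$ is restricted to the integers.

\subsection{A primitive of the unstable class}
The next function is the limit shape of \cite{MMY10}, or the H\"older cocycle of \cite{Bu14}.

\begin{lemma}\label{l.primitive}
For almost every $Y$ there is a continuous function $F$ on the universal cover of $Y$ which has periods $\chi$ and is constant on horizontal segments. It is unique up to an additive constant.
\end{lemma}

\begin{proof}
Let $-t_n\to-\infty$ be the integer times at which the geodesic lies in $\K$. Represent $\chi$ by a closed form of size $e^{-t_n/3+o(t_n)}$ on $g_{-t_n}Y$, and let $F_n$ be its primitive vanishing at a base point. The flat metrics at consecutive times are $e^{o(t_n)}$-bi-Lipschitz. So $F_{n+1}-F_n$, which descends to $Y$, is bounded by $e^{-t_n/3+o(t_n)}$. Thus $F_n$ converges uniformly. Horizontal segments shrink under $g_{-t_n}$, so the limit is constant on them. Uniqueness follows from the minimality of the horizontal flow.
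\end{proof}

We write $F(p,\tau)$ for the increment of $F$ along the trajectory from $p$ to $\phi^\tau p$. A point is \emph{regular} if its trajectory avoids the cone point. The line $\R\chi$ and the function $F$ are unchanged by $g_t$ and by the shears which preserve the horizontal direction.

\subsection{Periods are large}

\begin{lemma}\label{l.periods}
For almost every $Y$ the following holds for all large $t$ with $g_tY\in\K$. If $z\neq0$ is represented by a curve of length at most $e^{t/100}$ on $g_tY$, then $|\chi(z)|>e^{t/12}$.
\end{lemma}

\begin{proof}
For an integer $n\geq1$, put
$$r=e^{-n+n/15},\qquad R=e^{n+n/15},\qquad\rho=e^{-2n/15}.$$
Let $B_n$ be the set of $Y'\in\K$ which carry a class $z\neq0$ whose holonomy $(x,y)$ satisfies $|x|\leq r$ and $|y|\leq R$, and such that $N_{Y'}(z)\leq\rho$.

Fix $Y'\in\K$. By \eqref{e.liouville}, the holonomies of the classes with $N_{Y'}(z)\leq\rho$ form a $c/(2\rho)$-separated subset of $\R^2$ containing $0$. The norm $N_{Y'}$ is rotation invariant. So the measure of the set of rotations which send $Y'$ into $B_n$ is at most
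$$C\sum_{\substack{N_{Y'}(z)\leq\rho\\0<|\hol(z)|\leq2R}}\frac r{|\hol(z)|}\leq C'rR\rho^2=C'e^{-2n/15}.$$
Hence $\sum_n\nu(B_n)<\infty$. By the Borel--Cantelli lemma, almost every $Y$ satisfies $g_nY\notin B_n$ for all large $n$.

Suppose that $z$ is as in the statement but $|\chi(z)|\leq e^{t/12}$. The bound on its length gives $|\chi'(z)|\leq e^{-t/3+t/100+o(t)}$. Choose an integer $n=t/2+o(t)$ with $g_nY\in\K$. On $g_nY$, the holonomy of $z$ satisfies $|x|\leq r$ and $|y|\leq R$. Moreover,
$$N_{g_nY}(z)\leq e^{o(n)}\max\Big(\frac{|\chi(z)|}{\|\chi\|_{g_nY}},\frac{|\chi'(z)|}{\|\chi'\|_{g_nY}}\Big)\leq e^{-n/6+o(n)}\leq\rho .$$
So $g_nY\in B_n$, which is impossible for large $t$.
\end{proof}

\subsection{All high maxima lie on one segment}
Say that $Y$ is \emph{$L$-dominated} if the following two properties hold for $F$, and also for $-F$.
\begin{itemize}
\item[(i)] There is a horizontal segment $\Sigma$ of length at most $L$ such that, for every regular $p$, some $\tau\in[-L,L]$ satisfies $\phi^\tau p\in\Sigma$ and $F(p,\tau)\geq0$.
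\item[(ii)] There is a regular point $p$ with $F(p,\tau)\leq0$ for all $|\tau|\leq1$.
\end{itemize}

\begin{lemma}\label{l.dominated}
For some $L$, the $L$-dominated surfaces have positive measure.
\end{lemma}

\begin{proof}
Let $Y$ be as in Lemma \ref{l.primitive}. By Fubini's theorem, it suffices to show that a set of horizontal shears of $Y$ of positive measure are $L$-dominated for some $L$. We treat $F$; the same argument applies to $-F$.

In a periodic direction, let $\gamma_i$ be the cores and $h_i$ the heights of the cylinders. The cycle $\sum h_i\gamma_i$ is dual to a tautological class, so $H$ vanishes on it. By \eqref{e.liouville} there is more than one cylinder. In $\mathcal H(2)$ this means that there are two, and that one of them is bounded on each side by a single saddle connection, along which it is glued to the other.

Cores in different directions have linearly independent holonomies, hence linearly independent conjugate holonomies. So we can choose a periodic direction $\xi$ with $\chi(\gamma_1)\neq0$. Orient the cores upwards. Since $h_1\chi(\gamma_1)+h_2\chi(\gamma_2)=0$, one cylinder $C_+$ has a positive period and the other, $C_-$, has a negative period.

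On a strip covering $C_\pm$, the function $F$ depends only on the vertical coordinate $y$. It is linear in $y$ up to a bounded error. Hence there are $a,\kappa>0$ such that, along any piece of vertical trajectory of duration $\tau$ inside $C_\pm$,
\begin{equation}\label{e.drift}
\pm(\text{increment of }F)\geq\kappa\tau-a .
\end{equation}
None of these data changes under a shear. We consider shears for which the vertical flow is minimal and very close to $\xi$, on a fixed side. Each passage through a cylinder then lasts at least a time $D$, as large as we wish. We take $\kappa D\geq2a$.

Trajectories go from $C_+$ to $C_-$ only through one saddle connection $\beta$. Lift it to the universal cover, where it has heights $0\leq y\leq y_0$. Let $F_+(y)$ and $F_-(y)$ be the values of $F$ on the two adjacent strips. They agree on $[0,y_0]$. Define
$$G(y)=F_+(y)\ \text{ for }y\leq y_0,\qquad G(y)=F_-(y)\ \text{ for }y\geq0 .$$
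For \emph{every} trajectory crossing the lift of $\beta$, we have $F=G(y)$ during the passage before the crossing and the passage after it.

The function $G$ tends to $-\infty$ at both ends, so it has a maximum at some $y_*$. Let $\Sigma$ be the projection to $Y$ of the horizontal segment at height $y_*$ across
\begin{itemize}
\item the first strip, if $y_*\leq0$;
\item the second strip, if $y_*\geq y_0$;
\item both strips, if $0<y_*<y_0$.
\end{itemize}
Take $D>|y_*|+y_0+1$. Then each crossing of $\beta$ comes with a visit to $\Sigma$, at which $F$ is maximal over the two adjacent passages. This visit gives (ii).

Let $p\in C_+$ be regular, and follow it forwards to its first crossing of $\beta$. This takes a bounded time, by minimality, and the trajectory stays in the closure of $C_+$. If $p$ belongs to the last passage before the crossing, then $F$ at $p$ is at most its value at the associated visit to $\Sigma$. Otherwise the trajectory makes one partial passage and at least one full passage. By \eqref{e.drift}, $F$ increases by at least $\kappa D-2a\geq0$ up to the crossing, and the same conclusion holds. Points of $C_-$ are followed backwards in the same way. This proves (i).
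\end{proof}

\subsection{End of the proof of Theorem \ref{t.dichotomy}}
Choose $\K$ containing a set $E$ of positive measure made of $L$-dominated surfaces, and let $Y$ be typical. By (ii), applied at the visits of $g_tY$ to $E$, there are regular points $p_j\in Y$ and numbers $R_j\to\infty$ such that
$$F(p_j,\tau)\leq0\qquad(|\tau|\leq2R_j).$$

Let $|\tau|\leq R_j$ be large. Choose $t=(1-o(1))\log|\tau|$ with $g_tY\in E$ and $Le^t\leq|\tau|/4$. By (i), the trajectory of $p_j$ meets a horizontal segment of $Y$ of length at most $Le^{-t}$ at two times $\tau_1,\tau_2$ such that
$$|\tau_1|\leq\frac{|\tau|}4,\quad|\tau_2-\tau|\leq\frac{|\tau|}4,\quad F(p_j,\tau_1)\geq0,\quad F(p_j,\tau_2)\geq F(p_j,\tau).$$
Necessarily $F(p_j,\tau_1)=0$ and $F(p_j,\tau_2)\leq0$.

Close the trajectory from $\tau_1$ to $\tau_2$ along this segment. We get a class $z$ with $\chi(z)=F(p_j,\tau_2)$. It is nonzero, because its vertical holonomy is $\tau_2-\tau_1$, and it has length $e^{o(t)}$ on $g_tY$. Lemma \ref{l.periods} gives $\chi(z)<-e^{t/12}$. Therefore, for some $\tau_0$ independent of $j$,
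\begin{equation}\label{e.decay}
F(p_j,\tau)\leq-|\tau|^{1/13}\qquad(\tau_0\leq|\tau|\leq R_j).
\end{equation}

Let $T_0$ be a section of the vertical flow. Regard $\chi$ as an element of $\Gamma$ by evaluating it on the first return loops. Its Birkhoff sums $S_n\chi$ differ by a bounded amount from the increments of $F$, and return times are bounded above and below. Passing to a limit of itineraries in \eqref{e.decay}, we obtain a one-sided orbit $(y_n)$ of $T_0$ along which
$$S_n\chi\leq C-c|n|^{1/13}\qquad(n\in\Z).$$
Here $S_0\chi=0$ and $S_{n+1}\chi=S_n\chi+\chi_{\alpha_n}$, where $(\alpha_n)$ is the itinerary.

We conclude with the usual blow-up \cite{CG97}, \cite{Co02}. The numbers $e^{S_n\chi}$ are summable. Place intervals $J_n$ of these lengths in the order of the points $y_n$, so that they fill an interval up to a null set. Map $J_n$ affinely onto $J_{n+1}$. The slope is $e^{\chi_{\alpha_n}}$, and the order is preserved on each branch. So this map extends to an affine i.e.t. with log-slope vector $\chi$. Collapsing the $J_n$ semi-conjugates it to $T_0$, so it has the rotation number of $T_0$. The interval $J_0$ is wandering. \qed

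\end{document}
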